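\documentclass[11pt,twoside]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\ls}{\lesssim}
\newcommand{\lss}{\lessapprox}
\newcommand{\ka}{\kappa}
\newcommand{\g}{\gamma}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hd}[1]{\vskip 0.2 true cm{\bf #1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

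\title{Finite time blowup of small smooth solutions to 3D compressible Euler equations of Chaplygin and general gases with non-zero vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the compressible Euler equations of Chaplygin gases, small irrotational perturbations of a rest state are global, and so are small 2D axisymmetric perturbations with vorticity. F.~Hou and H.~Yin asked whether small perturbations are global without such restrictions. We show that in three dimensions smallness does not imply global existence. For every pressure law, the Chaplygin law included, there are smooth perturbations of the rest state, supported in the unit ball and arbitrarily small in every Sobolev norm, whose solutions blow up in finite time. The singularity is neither a shock nor an implosion. The vorticity blows up at one point, while the velocity, its divergence, the density perturbation and the density gradient stay uniformly small. The lifespan is the inverse of the size of the data up to logarithms, which matches the known lower bound. The proof uses the cascade of shear waves recently found for incompressible flows. The boundary value problem in time on which that cascade relies loses its coercivity in the presence of sound. We solve the hydrodynamical waves from both ends of the time interval and the acoustical waves forward in time, and control their interaction by a Morawetz estimate centered at the particle which becomes singular.
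\end{abstract}

\tableofcontents

\section{Introduction}

This paper studies whether a small smooth disturbance of a gas at rest can become singular because of its vorticity. The motion is governed by the 3D isentropic Euler equations
\begin{equation}\label{Euler}
\left\{
\begin{aligned}
&\p_t\rho+\dive(\rho u)=0,\\
&\p_t(\rho u)+\dive(\rho u\otimes u)+\na P(\rho)=0,\\
&\rho(0,x)=\rho_0(x),\quad u(0,x)=u_0(x),
\end{aligned}
\right.
\end{equation}
for the density $\rho$ and the velocity $u$, with $x\in\R^3$. We only assume that the pressure $P$ is smooth near $\rho=1$ and that $P'(1)>0$. After a change of the unit of time, $P'(1)=1$. This covers the polytropic gases and the Chaplygin gases
\begin{equation}\label{Chap}
P(\rho)=P_0-\frac B\rho .
\end{equation}

Under \eqref{Chap} all characteristic fields are linearly degenerate, and small sound waves do not steepen into shocks. Hou and Yin \cite{HY1} proved that small 2D axisymmetric flows of Chaplygin gases with non-zero vorticity are global. In \cite{HY2} they posed the open question whether, in each dimension $n\ge2$, small $C_0^\infty$ perturbations of a rest state are global without any symmetry. Our main result is:

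\hd{Theorem 1.1.} {\it Let $P$ be smooth near $\rho=1$ with $P'(1)=1$. There are constants $T_0,C,\ve_0>0$ and, for each $\ve\in(0,\ve_0)$, initial data $(\rho_0,u_0)\in C^\infty(\R^3)$ with $\supp(\rho_0-1,u_0)\subset\{|x|\le1\}$, such that the following statements hold.

(1) For every fixed $m$, $\|(\rho_0-1,u_0)\|_{H^m}=O(\ve|\log\ve|^{Cm})$ as $\ve\to0$.

(2) The lifespan $T_\ve$ of the smooth solution of \eqref{Euler} satisfies $T_0/2\le\ve T_\ve\le T_0$. Along one particle path $x(t)$,
\begin{equation}\label{blowup}
\int_0^{T_\ve}|\curl u(t,x(t))|\,dt=\infty .
\end{equation}

(3) On $[0,T_\ve)\times\R^3$,
\[
|u|\le C\ve,\qquad |\rho-1|+|\p_t\rho|+|\na\rho|+|\dive u|\le C\ve^2 .
\]

(4) The solution extends smoothly to $([0,T_\ve]\times\R^3)\setminus\{(T_\ve,x(T_\ve))\}$, and $u(t)$ stays bounded in $C^\alpha(\R^3)$ for every $\alpha<1$.}

\hd{Remark 1.1.} {\it For 3D Chaplygin gases, Theorem 1.1 shows that no smallness condition on finitely many norms of data supported in a fixed ball implies global existence. An isentropic flow also solves the full Euler system. Hence the question of \cite{HY2} has a negative answer for $n=3$, when smallness is understood as in the global existence theorem of \cite{HY1}. In \cite{HY2} the perturbation is written as an amplitude times a profile. Ours is $\sqrt\ve$ times a profile which depends on $\ve$ and tends to zero in $C_0^\infty$. We do not construct one fixed profile which blows up for a sequence of amplitudes, and we do not treat $n=2$.}

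\hd{Remark 1.2.} {\it Theorem 1.1 also applies to polytropic gases, where it gives a singularity at arbitrarily small Mach number. In a shock $\na\rho$ blows up, and in an implosion $\rho$ does. We know of no earlier singularity of \eqref{Euler} from smooth data in which $\rho$ stays positive and bounded in $C^1$.}

\hd{Remark 1.3.} {\it The classical energy method gives a lifespan of at least $c\|(\rho_0-1,u_0)\|_{H^3}^{-1}$, see \cite{Majda}. For Chaplygin gases, \cite{HY3} gives the lower bound $c/\delta$, where $\delta$ is the size of the initial vorticity. By (1) and (2), neither bound can be improved in general by more than a power of the logarithm.}

\hd{Remark 1.4.} {\it The data in Theorem 1.1 differ by $O(\ve^m)$ in $C^m$, for every $m$, from a compactly supported steady flow. They are finely tuned, and we do not claim that the blowup is stable.}

\vskip 0.2 true cm
We next describe the earlier work. For genuinely nonlinear gases two kinds of singularities are well understood.

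{\bf $\bullet$} Small data blow up by Sideris \cite{Sideris} and Alinhac \cite{Alinhac93}. The formation of shocks is described in \cite{Chr07,KWYY}, and in the presence of vorticity in \cite{LS,BSV}. In the last two works the vorticity remains bounded.

{\bf $\bullet$} Smooth implosions are constructed in \cite{MRRS}. In \cite{CCSV,Chen} the vorticity blows up as well, driven by an implosion in which the density becomes infinite.

\vskip 0.1 true cm
For Chaplygin gases the small data results have been positive.

{\bf $\bullet$} Irrotational flows are global because of the null conditions \cite{Chr86,Kl,Alinhac01}. See \cite{GY} for weakly decaying data.

{\bf $\bullet$} Symmetric flows with variable entropy or with vorticity are global by \cite{Godin,DWY,HY1}. Without symmetry, the lifespan is at least of the order of the inverse of the vorticity \cite{HY2,HY3}.

\vskip 0.1 true cm
The closest results concern the incompressible Euler equations.

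{\bf $\bullet$} Following the multiscale approach of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}, blowup from smooth data without forcing was proved by OpenAI \cite{OpenAI} on $\R^3$ (see also Zheng's exposition \cite{Zheng}), and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC} on the torus.

These results do not pass to \eqref{Euler} through the low Mach number limit. At a fixed Mach number that limit gives no information near the singular time, and the cascade strongly amplifies errors.

\vskip 0.1 true cm
Here is an outline of the proof. We build a sequence of approximate solutions. Each has a strong shear at one particle. This shear amplifies a localized wave of Craik--Criminale type \cite{CC}, which becomes the next and much stronger shear. Several ideas are taken from \cite{OpenAI,Zheng,ABC}. They are this amplification mechanism, the asymmetric wave profile which keeps the pressure Hessian bounded from above, and the use of that bound in a boundary value problem in time, with an endpoint term that localizes the initial velocity. We follow \cite{ABC} in using approximate solutions, smoothing, a time cutoff for each wave, and slowly increasing orders of accuracy. No theorem of these papers is used, and everything we need is proved below.

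The main new point is a right inverse for the linearized compressible operator
\[
\cL\eta=\eta_{tt}+H\eta-\na\big(c^2\rho^{-1}\dive(\rho\eta)\big),
\]
where $\eta$ is the displacement of the particles and $H$ is the Hessian of the enthalpy. Its norm has to be polynomial in the frequency of the background. The Cauchy problem has no such bound, since the flow is designed to be unstable. The argument of \cite{OpenAI,ABC} fails too, because the last term makes the action unbounded below on every time interval. We split the linearized velocity into a hydrodynamical part and an acoustical part. The first is found from a boundary value problem in time and the second from a Cauchy problem. They are coupled through $\na u$, which is not bounded in $L^1_tL^\infty_x$ along the sequence. However, $\na u$ is large only very close to one particle, and sound leaves that region quickly. A Morawetz estimate with a singular weight turns this into a contraction whose constant does not depend on the number of waves. At higher order the coupling gains a derivative, so no further smallness is needed.

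The second point is the start of the cascade. It requires small compactly supported data whose solution is under control while disturbances grow faster than any power of $1/\ve$. We use an exact steady flow, obtained by inserting a centrifugally unstable layer in Gavrilov's vortex ring \cite{Gav}. One of the two couplings which are positive in \cite{OpenAI,ABC} vanishes for this flow. We therefore prove an amplification lemma which needs only an upper bound on that coupling.

Section 2 contains the steady flow and the class of approximate solutions. The acoustical and hydrodynamical waves are analyzed in Sections 3 and 4, and they are combined in Section 5. Section 6 proves the amplification along one particle path, and Section 7 turns the amplified wave into a new approximate solution. The induction is closed in Section 8.

\vskip 0.1 true cm
The following conventions are used throughout.

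{\bf $\bullet$} $c^2=P'(\rho)$, and $p(\rho)=\int_1^\rho P'(s)s^{-1}ds$ is the enthalpy.

{\bf $\bullet$} $(\na u)_{ij}=\p_ju_i$ and $(a\otimes b)_{ij}=a_ib_j$. Matrices carry the operator norm, and $H\le C$ means $\zeta\cdot H\zeta\le C|\zeta|^2$ for all $\zeta$.

{\bf $\bullet$} $\|\cdot\|$ is the norm of $L^2(\R^3)$ and $\|\cdot\|_{L^2_t}$ that of $L^2([0,T]\times\R^3)$. We set
\[
\|g\|_m=\sum_{|\alpha|\le m}\sup_{0\le t\le T}\|\p_{t,y}^\alpha g(t)\|,
\]
and $\cH$ is the space of smooth $g(t,y)$ for which all these norms are finite.

{\bf $\bullet$} $A\ls B$ means $A\le CB$, and $A\lss B$ means $A\le Ce^{C\sqrt{\log K}}B$, where $K$ is the frequency parameter of Definition 2.2. The constant $C$ may depend on $P$, on the order of differentiation and on the sequence $(C_m)$ in Definition 2.2. It never depends on $\ve$, $K$ or $T$.

{\bf $\bullet$} $\chi_0$ is a fixed smooth radial function with $0\le\chi_0\le1$, $\chi_0=1$ for $|x|\le1/4$ and $\chi_0=0$ for $|x|\ge1/2$.

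\section{Some preliminaries}

We start from the following result of Gavrilov \cite{Gav}; see also \cite{CLV}.

\hd{Lemma 2.1.} {\it There are $U\in C_0^\infty(\R^3;\R^3)$, $U\not\equiv0$, and $\Pi\in C_0^\infty(\R^3)$ such that}
\[
U\cdot\na U+\na\Pi=0,\qquad\dive U=0,\qquad U\cdot\na\Pi=0 .
\]

If $\na\Pi$ vanished identically, the particles would move on straight lines and leave the support of $U$. So, after a translation and a dilation, $\na\Pi(0)\ne0$ and $U,\Pi$ are supported in $\{|x|\le1/4\}$. Let $\Phi_t$ be the flow of $U$. Since $\Pi\circ\Phi_t=\Pi$, the vector $\na\Pi$, and hence also $U$, does not vanish on the path $\Phi_t(0)$. Put $C_0=3\sup|\na^2\Pi|$ and fix $T_0>0$ with
\begin{equation}\label{T0}
2C_0T_0^2+T_0\le\tfrac12 .
\end{equation}

System \eqref{Euler} is invariant under $(t,x)\to(\ve t,\ve x)$. Until the end of Section 8 we use the variables in which the data are supported in $\{|x|\le\ve\}$ and the blowup time lies in $[T_0/2,T_0]$. With the absolute constant $D$ of Lemma 6.2, set
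\begin{equation}\label{par0}
K_0=\ve^{-2},\quad \g_0=(\log K_0)^{-2},\quad h_0=\g_0^{-D},\quad\Lambda=h_0^2,\quad\chi(y)=\chi_0(y/\ve).
\end{equation}
Define $\mu$ by $\mu\,(|U||\na\Pi|)(\Phi_{T_0/2}(0))=h_0$, and let $A(s)=1-\frac12\tanh(2\mu(s-\Pi(0)))$. We define $(\rho_s,u_s)$ by
\begin{equation}\label{steady}
u_s(x)=\ve\,(A(\Pi)U)(x/\ve),\qquad p(\rho_s(x))=\ve^2\int_0^{\Pi(x/\ve)}A(s)^2ds .
\end{equation}
Lemma 2.1 gives $\dive u_s=u_s\cdot\na\rho_s=0$ and $u_s\cdot\na u_s+\na p(\rho_s)=0$. Thus \eqref{steady} is a steady solution of \eqref{Euler}; see \cite{FF} for related steady flows with variable density. Since $A'\le0$,
\begin{equation}\label{steady2}
\na u_s=A\na U+A'\,U\otimes\na\Pi,\qquad \na^2p(\rho_s)=A^2\na^2\Pi+2AA'\,\na\Pi\otimes\na\Pi\le C_0 .
\end{equation}
The particle map of this flow is $X_0(t,y)=\ve\Phi_{tA(\Pi(y/\ve))}(y/\ve)$.

We work with particle maps. Let $T\in[T_0/2,T_0]$, and let $X-y\in\cH$ with $\det\p_yX$ close to $1$. Then $X(t,\cdot)$ is a diffeomorphism of $\R^3$. Set
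\[
F=\p_yX,\quad\rho=\frac{\rho_s(y)}{\det F},\quad u=X_t,\quad M=F_tF^{-1},\quad H=-F_{tt}F^{-1}=-M_t-M^2 .
\]
From now on $\p_t$ is taken at fixed $y$. The symbols $\na=F^{-T}\na_y$ and $\dive$ refer to $x=X(t,y)$, so that $M=\na u$. The mass equation holds automatically, and the momentum equation is the vanishing of the residual
\[
\cR(X)=X_{tt}+\na p(\rho).
\]
Write $\dive_\rho\eta=\rho^{-1}\dive(\rho\eta)$. The chain rule and Piola's identity give
\begin{equation}\label{ident}
\begin{gathered}
\na(g_t)=(\p_t+M^T)\na g,\qquad (\p_t+M)(\p_t-M)=\p_t^2+H,\\
\dive_\rho\eta=\rho_s^{-1}\dive_y(\rho_sF^{-1}\eta),\qquad(\dive_\rho\eta)_t=\dive_\rho(\eta_t-M\eta).
\end{gathered}
\end{equation}
A variation $\eta$ of $X$ changes $p$ by $-c^2\dive\eta$, and the operator $\na$ by $-(\na\eta)^T\na$. Since $\na\cR=\na^2p-H$, the derivative of $\cR$ is
\begin{equation}\label{lin}
\cR'(X)\eta=\cL\eta+(\na\cR)\eta,\qquad\cL\eta=\eta_{tt}+H\eta-\na(c^2\dive_\rho\eta).
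\end{equation}

Below, $c_*>0$ is a small constant which depends only on $P$. It is fixed in Lemmas 2.4 and 3.1.

\hd{Definition 2.2.} {\it Let $K\ge K_0$ and $\frac12\le\lambda\le1$. The map $X$ is $(K,\lambda)$-admissible with constants $(C_m)$ if
\begin{gather}
\|X-y\|_m\le C_mK^{m+1}\quad(m\ge0),\qquad |F|+|M|+|H|\le e^{\sqrt{\log K}},\label{A1}\\
|\rho-1|+|\na\rho|+|u|+|\dive u|\le\lambda c_*,\label{A2}\\
|F|\le\lambda(4+|y|^{-1/2}),\qquad|M|\le\lambda\Lambda^{-2}(1+|y|^{-1/16}),\label{A3}\\
H\le2\lambda C_0,\qquad|M(0,y)|\le\lambda+\Lambda\chi(y)^2 .\label{A4}
\end{gather}}

The map $X_0$ is the identity for $|y|\ge\ve/4$. It satisfies $|\p^\alpha(X_0-y)|\ls(\mu/\ve)^{|\alpha|}$ and $|F|+|M|+|H|\ls\mu$, and $\mu$ is comparable to $|\log\ve|^{2D}$. Hence, for small $\ve$, $X_0$ is $(K_0,\frac12)$-admissible with constants $(c_m^0)$ independent of $\ve$.

For an admissible $X$ we put $\ka=K^{20}$, $\sigma=1+|X(t,y)-X(t,0)|^{-1/4}$ and
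\[
|g|_m=\sum_{|\alpha|\le m}\ka^{-|\alpha|}\|\p_y^\alpha g\|,\qquad\nn g_m=\sum_{|\alpha|\le m}\ka^{-|\alpha|}\sup_t\|\p_{t,y}^\alpha g\| .
\]

\hd{Lemma 2.3.} {\it Let $X$ be $(K,1)$-admissible.

(1) Each $b\in\{F^{\pm1},F_t,M,H,\rho^{\pm1},\rho_s^{\pm1},c^{\pm1},\Lambda\chi^2\}$ satisfies $|\p^\alpha_{t,y}b|\lss\ka^{|\alpha|/2}$. Moreover $\|\cR(X)\|_m\ls\ka^{(m+1)/2}$.

(2) $|M|\le C\Lambda^{-2}\sigma^{1/2}$ with an absolute constant $C$.

(3) If $\|Y\|_5\le\ka^{-1}$ and $K$ is large, then replacing $X$ by $X+Y$ changes $\rho,\na\rho,u,\dive u,F,M,H$ by at most $K^{-1}$.}

\vskip 0.1 true cm
{\bf Proof.} By \eqref{A1} and Sobolev embedding, the derivatives of order $j\ge1$ of $F,F_t,F_{tt}$ are $O(K^{7j})$ in $L^2\cap L^\infty$. The same is true of $\rho_s$ and $\chi$. As $\det F$ is close to $1$, the chain rule gives (1). It also shows that the changes in (3) are $\lss K^7\|Y\|_5$. By \eqref{A3}, $|X(t,y)-X(t,0)|\le6|y|^{1/2}$ for $|y|\le1$. So $1+|y|^{-1/8}\le C\sigma$, and (2) follows. \hfill$\square$

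\vskip 0.1 true cm
By (1), replacing $\p_y$ by $\p_x$ in $|g|_m$ gives an equivalent norm in the sense of $\lss$. Let $\ip\cdot\cdot$ be the scalar product for the measure $\rho\,dx=\rho_s\,dy$. Let $\QQ$ be the orthogonal projection onto the gradients $\na\psi$, $\psi\in\dot H^1$. Then $\PP=I-\QQ$ projects onto the kernel of $\dive_\rho$.

\hd{Lemma 2.4.} {\it Let $X$ be $(K,1)$-admissible and $\QQ g=\na\psi$. Then
\begin{gather}
\|\sigma^{-1}\QQ g\|\le C\|\sigma^{-1}g\|\quad\text{with an absolute constant }C,\label{Qw}\\
|\QQ g|_m\lss|g|_m,\qquad|\na\psi_t|_m\lss|g|_m+|g_t|_m,\label{Qm}\\
|\QQ g|_m\lss|g|_{m-1}+\ka^{-1}|\dive_\rho g|_{m-1}\quad(m\ge1).\label{Qgain}
\end{gather}}

{\bf Proof.} We have $\na\psi=\na\Delta^{-1}\dive(\rho g+(1-\rho)\na\psi)$. The weight $\sigma^{-2}$ is comparable to $\min(1,|x-X(t,0)|^{1/2})$, which belongs to the class $A_2$. So $\na\Delta^{-1}\dive$ is bounded on $L^2(\sigma^{-2}dx)$, see \cite[Chapter V]{Stein}. This gives \eqref{Qw} when $c_*$ is small. In the variable $y$,
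\[
\dive_y(\rho_sF^{-1}F^{-T}\na_y\psi)=\dive_y(\rho_sF^{-1}g)=\rho_s\dive_\rho g .
\]
Apply $\p_y^\alpha$ or $\p_y^\alpha\p_t$ with $|\alpha|=m$, and test with the same derivative of $\psi$. The inverse of the ellipticity constant is $\lss1$, and Lemma 2.3 (1) bounds the commutators by norms of lower order. Induction on $m$ gives \eqref{Qm}. For \eqref{Qgain}, use the last form of the right hand side and move one derivative from it to the test function. \hfill$\square$

\hd{Lemma 2.5.} {\it There are linear operators $S_K$ on $\cH$, $K\ge1$, such that for $m\le n$
\[
\|S_Kg\|_m\ls K^m\|g\|_0,\qquad\|g-S_Kg\|_m\ls K^{m-n}\|g\|_n,\qquad\|g\|_m\ls\|g\|_0^{1/2}\|g\|_{2m}^{1/2}.
\]
The constants depend only on $m,n$ and $T_0$.}

\vskip 0.1 true cm
{\bf Proof.} Extend $g$ to $t\in\R$ by Seeley's reflection \cite{Seeley}, which is bounded for all the norms $\|\cdot\|_m$. Then convolve in $(t,y)$ with $K^4\varphi(K\cdot)$, where $\varphi$ is a Schwartz function with $\hat\varphi=1$ near the origin. The first two bounds follow from Young's inequality and Taylor's formula. The third follows by optimizing in $K$. \hfill$\square$

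\section{On the analysis of the acoustical waves}

In Sections 3 and 4 and in Lemma 5.1, $X$ is $(K,1)$-admissible. The first lemma is a local energy estimate in the spirit of \cite{Mor,HWY}. Its constant does not involve $\sup|M|$.

\hd{Lemma 3.1.} {\it Let $W=(a,q)\in\cH$, where $a$ is a gradient, and set
\[
G=(G_1,G_2)=(a_t+\na q,\ q_t+c^2\dive a).
\]
Then, with a constant depending only on $P$,}
\begin{equation}\label{mor}
\sup_{[0,t]}\|W\|^2+\int_0^t\|\sigma W\|^2dt'\ls\|W(0)\|^2+\int_0^t\|\sigma^{-1}G\|^2dt',\qquad t\le T.
\end{equation}

{\bf Proof.} By \eqref{A2}, $|\dive u|+|\na c|+|c_t|\ls1$. Hence $E=\int(|a|^2+c^{-2}q^2)dx$ satisfies
\begin{equation}\label{en}
|E'|\ls E+\|\sigma W\|\,\|\sigma^{-1}G\| .
\end{equation}
Put the origin of $x$ at $X(t,0)$ and let $r=|x|$. The particles then have speed at most $2c_*$. Write $a=\na\varphi$ with $\varphi\in\dot H^1$. By \eqref{ident}, $\varphi_t=-q+g$, where $\na g=G_1+M^Ta$. If $w(r)>0$ is bounded and nondecreasing, then $\dive(wx/r^2)\ge w/r^2$. Integration by parts with $w=1$ and $w=\sigma^{-2}$ gives the Hardy inequalities
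\begin{equation}\label{hardy}
\|r^{-1}\varphi\|\ls E^{1/2},\qquad\|\sigma^{-1}r^{-1}g\|\ls\|\sigma^{-1}\na g\|\ls\|\sigma^{-1}G\|+E^{1/2}.
\end{equation}
The last step uses Lemma 2.3 (2).

Let $\psi=r^{-1/2}\chi_0$ and $I=\int c^{-2}q\,\psi\,(x\cdot a+\varphi)\,dx$. Then $|I|\ls E$ and
\[
I'=-\int\psi\,(x\cdot a+\varphi)\dive a\,dx-\int c^{-2}\psi\,q\,(x\cdot\na q+q)\,dx+I_1+I_2 .
\]
Here $I_1$ collects the terms with $G$, $g$, $c_t$ or $\dive u$. Since $r\psi\ls\sigma^{-1}$, \eqref{hardy} gives $|I_1|\ls E+\|\sigma^{-1}G\|^2$. The term $I_2$ comes from the time derivatives of $\psi$ and $x$ along the particles, so
\[
|I_2|\ls c_*\int_{r<1}r^{-1/2}|q|\,(|a|+r^{-1}|\varphi|)\,dx .
\]
We integrate by parts in the two main terms, using $\curl a=0$. With $a_r=x\cdot a/r$, their sum is
\[
\int\Big(r\psi'a_r^2+\frac{\psi-r\psi'}2|a|^2-\frac{\Delta\psi}2\varphi^2+\frac{\psi+r\psi'}{2c^2}q^2\Big)dx+O(E).
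\]
The region $r\ge1/4$ contributes $O(E)$. For $r<1/4$ the integrand is at least
\[
\tfrac14r^{-1/2}(|a|^2+c^{-2}q^2)+\tfrac18r^{-5/2}\varphi^2 .
\]
This absorbs $I_2$, up to $O(E)$, when $c_*$ is small. Therefore
\[
\int_0^t\|\sigma W\|^2dt'\ls\sup_{[0,t]}E+\int_0^t\|\sigma^{-1}G\|^2dt' .
\]
Together with \eqref{en}, Young's inequality and Gronwall's inequality, this proves \eqref{mor}. \hfill$\square$

\hd{Lemma 3.2.} {\it Let $\Omega=M-M^T$, $g\in\cH$, and let $a_0\in H^\infty$ be a gradient at $t=0$. The problem
\begin{equation}\label{ac}
a_t+M^Ta+\na q=\QQ(g-\Omega a),\qquad(c^{-2}q)_t+\dive_\rho a=0,\qquad(a,q)(0)=(a_0,0)
\end{equation}
has a unique solution $W=(a,q)\in\cH$, and $a$ is a gradient. With a constant depending only on $P$,
\begin{equation}\label{ac0}
\sup_t\|W\|+\|\sigma W\|_{L^2_t}\ls\|a_0\|+\|\sigma^{-1}g\|_{L^2_t}.
\end{equation}
For $m\ge1$,}
\begin{equation}\label{acm}
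\sup_t|W|_m\lss|a_0|_m+\sup_t\big(|W|_{m-1}+|g|_{m-1}+|g_t|_{m-1}\big).
\end{equation}

{\bf Proof.} The system is linear and symmetric hyperbolic, apart from the operator $\QQ\Omega$, which is bounded on each $H^m$ and smooth in $t$. So it has a unique solution in $\cH$. Since $(F^Ta)_t=F^T(a_t+M^Ta)$ is a gradient in $y$, the field $a$ remains a gradient in $x$. By \eqref{A2}, \eqref{Qw} and Lemma 2.3 (2), the source in Lemma 3.1 satisfies $\|\sigma^{-1}G\|\ls\|\sigma^{-1}g\|+\|W\|$. Then \eqref{mor} and Gronwall's inequality give \eqref{ac0}.

To prove \eqref{acm}, write $\QQ g=\na\psi$ and $\tilde q=q-\psi$. Then
\begin{equation}\label{ac2}
\begin{aligned}
a_t+\na\tilde q&=-M^Ta-\QQ\Omega a,\\
\tilde q_t+c^2\dive a&=-\psi_t-c^2\big((c^{-2})_tq+a\cdot\na\log\rho\big).
\end{aligned}
\end{equation}
As $\Omega$ is antisymmetric and $\na a$ is symmetric, $\dive_\rho(\Omega a)=\rho^{-1}\p_i(\rho\Omega_{ij})a_j$. Hence \eqref{Qgain} gives
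\begin{equation}\label{Omega}
|\QQ\Omega a|_m\lss|a|_{m-1}.
\end{equation}
Apply $\p_x^\alpha$ with $|\alpha|=m$ to \eqref{ac2}, and use Lemma 3.1 for $W^\alpha=\ka^{-m}\p_x^\alpha(a,\tilde q)$. Note that
\[
[\p_x^\alpha,\p_t]=\sum_{0<\beta\le\alpha}\binom\alpha\beta\p_x^\beta u\cdot\na\p_x^{\alpha-\beta}.
\]
In the local terms of the source which contain $m$ derivatives of $(a,\tilde q)$, the coefficients are $O(1+|M|)=O(\sigma)$. These terms contribute at most $C\sum_{|\alpha'|=m}\|W^{\alpha'}\|$ to $\|\sigma^{-1}G\|$, where $C$ depends only on $m$ and $P$. By Lemma 2.3 (1), \eqref{Qm} and \eqref{Omega}, all other terms have $L^2$ norm
\[
\lss|W|_{m-1}+|\na\psi|_{m-1}+|\na\psi_t|_{m-1}\lss|W|_{m-1}+|g|_{m-1}+|g_t|_{m-1}.
\]
Finally $\ka^{-m}\|\p_x^\alpha\psi\|\lss|g|_{m-1}$, which lets us pass between $q$ and $\tilde q$. Gronwall's inequality yields \eqref{acm}. \hfill$\square$

\section{On the analysis of the hydrodynamical waves}

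The next lemma is the variational argument of \cite{OpenAI,Zheng,ABC}, adapted to the constraint $\dive_\rho\zeta=0$.

\hd{Lemma 4.1.} {\it For $g\in\cH$ there is $\zeta\in\cH$, depending linearly on $g$, such that $\zeta$ and $w=\zeta_t-M\zeta$ satisfy
\begin{equation}\label{hy}
\dive_\rho\zeta=\dive_\rho w=0,\qquad w_t+Mw=\PP g+2\QQ(Mw),\qquad w(0)=\PP(\Lambda\chi^2\zeta(0)).
\end{equation}
With an absolute constant in the first bound,}
\begin{equation}\label{hyest}
\sup_t\|\zeta\|+\|\zeta_t\|_{L^2_t}\ls\|g\|_{L^2_t},\qquad\sup_t\big(|\zeta|_m+|w|_m+|w_t|_m\big)\lss\sup_t|g|_m .
\end{equation}

{\bf Proof.} Let $\mathcal V$ be the space of fields $\zeta=\rho_s^{-1}Fz$ with $z\in H^1([0,T];L^2)$, $\dive_yz=0$ and $z(T)=0$. For such a field $w=\rho_s^{-1}Fz_t$, so the first condition in \eqref{hy} follows from \eqref{ident}. On $\mathcal V$ define
\[
\mathcal B(\zeta,\zeta')=\int_0^T\big(\ip{\zeta_t}{\zeta'_t}-\ip{H\zeta}{\zeta'}\big)dt+\ip{(M+\Lambda\chi^2)\zeta}{\zeta'}\big|_{t=0}.
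\]
At each time $\ip\zeta\zeta\le T\int_0^T\ip{\zeta_t}{\zeta_t}dt$. By \eqref{A4} and \eqref{T0},
\[
\mathcal B(\zeta,\zeta)\ge(1-2C_0T^2-T)\int_0^T\ip{\zeta_t}{\zeta_t}dt\ge\frac12\int_0^T\ip{\zeta_t}{\zeta_t}dt .
\]
The Lax--Milgram theorem gives a unique $\zeta\in\mathcal V$ with $\mathcal B(\zeta,\zeta')=-\int_0^T\ip g{\zeta'}dt$ for all $\zeta'\in\mathcal V$. It satisfies the first bound in \eqref{hyest}.

In terms of $z$, the space is invariant under translations in $y$. The coefficients of $\mathcal B$ obey the bound in Lemma 2.3 (1), and $\|z_t\|_{L^2_t}^2\lss\mathcal B(\zeta,\zeta)$. Difference quotients and induction on $m$ therefore give
\begin{equation}\label{zt}
\int_0^T|z_t|_m^2\,dt\lss\sup_t|g|_m^2 .
\end{equation}
Let $\PP_0$ be the Leray projection in $y$. The weak equation expresses the time derivative of $\PP_0(\rho_s^{-1}F^TFz_t)$ in terms of $z,z_t,g$. The operator $\PP_0\rho_s^{-1}F^TF$ is invertible on divergence free fields in each $H^m$, and it is smooth in $t$. Hence $z\in\cH$.

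Integration by parts in $t$ now gives $\PP(\zeta_{tt}+H\zeta-g)=0$ and the last condition in \eqref{hy}. By \eqref{ident}, $\zeta_{tt}+H\zeta=w_t+Mw$ and $\QQ(w_t-Mw)=0$. This proves the equation in \eqref{hy}. That equation and \eqref{Qm} give $|w_t|_m\lss|w|_m+|g|_m$. Combined with \eqref{zt}, this yields the second bound in \eqref{hyest}. \hfill$\square$

\section{The linearized problem and the treatment of the residual}

We say that $\eta\in\cH$ has {\it localized data} if $\eta(0)=0$ and $\supp\eta_t(0)\subset\{|y|\le\ve/2\}$.

\hd{Lemma 5.1.} {\it If $\ve$ is small, depending only on $P$, there is a linear map $\cS:\cH\to\cH$ such that $\cL\cS f=f$, $\cS f$ has localized data, and}
\begin{equation}\label{inverse}
\nn{\cS f}_m\ls\ka^2\nn f_m\qquad(m\ge0).
\end{equation}

{\bf Proof.} Given $a\in\cH$, let $(\zeta,w)$ come from Lemma 4.1 with $g=f-\Omega a$. Then let $(\hat a,\hat q)$ solve \eqref{ac} with $g=f-2Mw$ and $a_0=\QQ(\Lambda\chi^2\zeta(0))$. By Lemma 2.3 (2), $|\Omega|\ls\Lambda^{-2}\sigma$ and $\sigma^{-1}|Mw|\ls|\zeta_t|+|\zeta|$. So \eqref{hyest} and \eqref{ac0} give, with constants depending only on $P$,
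\[
\|\zeta_t\|_{L^2_t}\ls\|f\|_{L^2_t}+\Lambda^{-2}\|\sigma a\|_{L^2_t},\qquad
\sup_t\|(\hat a,\hat q)\|+\|\sigma\hat a\|_{L^2_t}\ls\Lambda\|\zeta_t\|_{L^2_t}+\|f\|_{L^2_t}.
\]
As $\Lambda\to\infty$ when $\ve\to0$, the affine map $a\mapsto\hat a$ is a contraction for the norm $\|\sigma a\|_{L^2_t}$.

Iterate this map from $a=0$. Let $N_m$ be the supremum of $|(a,q)|_m$ over all times and all iterates. Then $N_0\lss\nn f_0$. Since $\dive_\rho(\chi^2\zeta)=\zeta\cdot\na\chi^2$, \eqref{Qgain} gives $|a_0|_m\lss|\zeta(0)|_{m-1}$. Hence \eqref{acm}, and \eqref{hyest} at order $m-1$, yield
\[
N_m\lss N_{m-1}+\ka\nn f_m\qquad(m\ge1).
\]
Thus $N_m\lss\ka\nn f_m$. By interpolation the iterates converge in $C([0,T];H^m)$ for every $m$.

For the limit put $v=w+a$. Adding \eqref{hy} and \eqref{ac}, we find
\[
v_t+Mv+\na q=f,\qquad(c^{-2}q)_t+\dive_\rho v=0,\qquad(v,q)(0)=(\Lambda\chi^2\zeta(0),0).
\]
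In particular $v,q\in\cH$. Define $\cS f=\eta=F\int_0^tF^{-1}v\,dt'$. Then $\eta_t-M\eta=v$, and $\eta$ has localized data. By \eqref{ident}, $q=-c^2\dive_\rho\eta$ and $\cL\eta=f$. We have $|\eta|_m+|\eta_t|_m\lss\ka\nn f_m$. The equation $\cL\eta=f$ replaces two time derivatives by at most two space derivatives. Induction on the number of time derivatives gives $\nn\eta_m\lss\ka\nn f_m$, and \eqref{inverse} follows. \hfill$\square$

\hd{Lemma 5.2.} {\it Let $N\ge10$ and $N'$ be integers. Let $X$ be $(K,1)$-admissible with $\|\cR(X)\|_0\le K^{-100N}$, and let $K$ be large in terms of $N,N'$ and $(C_m)$. Then there is $\eta\in\cH$ with localized data such that
\[
\|\eta\|_N\le\ka^{-N},\qquad\|\eta\|_m\le C_m'\ka^m\quad(m\ge0),\qquad\|\cR(X+\eta)\|_3\le\ka^{-N'} .
\]
The constants $C'_m$ depend only on $P,N,N'$ and $(C_m)$.}

\vskip 0.1 true cm
{\bf Proof.} Let $r=\ka^{1-5N/2}\le\ka^{-24}$. Lemmas 2.3 (1) and 2.5 give $\nn{\cR(X)}_m\ls r$ for all $m$. The expression $\na p(\rho)$ is linear in $(\p_y^2X,\p_y\rho_s)$. Its coefficients are polynomials in $F$ multiplied by smooth functions of $(\rho_s,\det F)$. If $\nn\eta_{m+4}+\nn{\eta'}_{m+4}\ls\ka^{-4}$, then \eqref{lin}, Taylor's formula and Sobolev embedding give
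\begin{equation}\label{quad}
\nn{\cR(X+\eta+\eta')-\cR(X+\eta)-\cL\eta'}_m\ls\ka^{10}\big(r+\nn\eta_{m+4}+\nn{\eta'}_{m+4}\big)\nn{\eta'}_{m+4}.
\end{equation}
Set $\eta^0=0$ and $\eta^{i+1}=\eta^i-\cS\cR(X+\eta^i)$, where $\cS$ always belongs to $X$. By \eqref{inverse}, \eqref{quad} and induction on $i$,
\[
\nn{\eta^i}_m\ls\ka^2r,\qquad\nn{\cR(X+\eta^i)}_m\ls\ka^{-i}r\qquad(m\ge0),
\]
with constants which also depend on $i$. Take $\eta=\eta^{N'}$, and note that $\ka^{N+2}r\le\ka^{-N-2}$. \hfill$\square$

\section{Amplification along one particle path}

For a matrix function $B(t)$, the Craik--Criminale equations for a wave vector $\xi$ and an amplitude $v$ are
\begin{equation}\label{CC}
\dot\xi=-B^T\xi,\qquad\dot v=-Bv+\frac{2\,\xi\cdot Bv}{|\xi|^2}\,\xi,\qquad\xi\cdot v=0 .
\end{equation}
The constraint is propagated by the two equations, and $|\dot v|=|Bv|$. To a solution we attach the orthonormal frame $e_1=\xi/|\xi|$, $e_2=v/|v|$, $e_3=\pm e_1\times e_2$, and we write $B_{ij}=e_i\cdot Be_j$.

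\hd{Definition 6.1.} {\it A smooth matrix function $M(t)$ is an $(h,\g)$-shear at $t_0$ if $M=B+v\otimes\xi+E$ on $[t_0,t_0+h^{-1/3}]$, where $|B|+|\dot B|\le h^{1/D}$, $|E|\le2/h$, $(\xi,v)$ solves \eqref{CC}, and at $t=t_0$}
\begin{equation}\label{shear}
|v||\xi|=h,\qquad B_{12}\ge\g,\qquad|B_{32}|\le\g^2B_{12}.
\end{equation}

\hd{Lemma 6.2.} {\it There is an absolute constant $D\ge100$ with the following property. Let $\g$ be sufficiently small, $\g^{-1}\le h^{1/D}$, and let $M$ be an $(h,\g)$-shear at $t_0$. Put $h_+=h^{5D}$ and $\g_+=\g^2$. Then there is $t_+\ge t_0+1/h$ with $T_+:=t_++h_+^{-1/3}\le t_0+h^{-1/3}$, and there is a solution $(\xi_+,v_+)$ of \eqref{CC} with matrix $M$ on $[t_0,T_+]$, such that

(1) $\xi_+\cdot Mv_+\ge0$, $1\le|\xi_+|\le h$ and $0<|v_+|\le hh_+$;

(2) $|v_+(t')|\le h|v_+(t)|$ for $t'\le t$, and $|v_+(t_0)|\le hh_+e^{-1/(24\g)}$;

(3) at $t=t_+$, \eqref{shear} holds with $(M,\xi_+,v_+,h_+,\g_+)$ in place of $(B,\xi,v,h,\g)$.}

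\vskip 0.1 true cm
{\bf Proof.} Let $b=h^{1/D}$, $\nu=B_{12}(t_0)$ and $\beta=B_{32}(t_0)/\nu$. Choose the sign of $e_3$ so that $0\le\beta\le\g^2$. Put
\[
\delta=\sqrt{\nu/h},\qquad\tau=\sqrt{\nu h}\,(t-t_0)\in[0,5\g^{-5}],\qquad s=10+\g\tau+\beta\tau^2 .
\]
A prime denotes $d/d\tau$. We write $O_*(a)$ for a quantity bounded by $b^Ca$, where $C$ is independent of $D$. Since $\delta\le b^{(1-D)/2}$, we can fix $D$ so that each of the finitely many terms $O_*(\delta)$ below is at most $b^{-20}$, and so that $t-t_0=O_*(\delta)\le h^{-1/3}$. Note that $s\le b^9$.

From \eqref{CC},
\begin{equation}\label{frame}
\dot e_2=B_{12}e_1-B_{32}e_3,\qquad\dot e_1\cdot e_2=-B_{12},\qquad|\dot e_i|\ls b .
\end{equation}
Hence $B_{12}=\nu+O_*(\delta)$, $B_{32}=\nu\beta+O_*(\delta)$ and $|v||\xi|=h(1+O_*(\delta))$.

\vskip 0.1 true cm
{\bf Step 1: the wave vector.} Write $\xi_+=\xi_1e_1+\delta\xi_2e_2+\xi_3e_3$, with $(\xi_1,\xi_2,\xi_3)=(10,-\g,1)$ at $\tau=0$. In the derivative of $\xi_+\cdot e_2$, the two terms with $B_{12}$ cancel by \eqref{frame}. Up to errors $O_*(\delta)\sum|\xi_i|$ we obtain
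\[
\xi_1'=-\xi_2,\qquad\xi_2'=-2\beta\xi_3,\qquad\xi_3'=0 .
\]
This system is nilpotent, so its propagator is $O_*(1)$. Duhamel's formula gives
\[
(\xi_1,\xi_2,\xi_3)=(s,-s',1)+O_*(\delta).
\]

{\bf Step 2: the amplitude.} Write $v_+=V(-\delta re_1+e_2+\delta r_3e_3)$ on an interval where $V>0$ and $|r|\le1$. The constraint gives $r_3=sr+s'+O_*(\delta)$. In the frame $(e_1,e_2,e_3)$,
\[
Mv_+=\nu V\big(1+O_*(\delta),\ -r/\delta+O_*(1),\ \beta+O_*(\delta)\big),
\]
and, up to sign, $\xi_+\times v_+=V\big(-1+O_*(\delta),\,-\delta(r+sr_3)+O_*(\delta^2),\,s+O_*(\delta)\big)$. With $J=s+\beta+rs'$, it follows that
\begin{equation}\label{couplings}
\begin{aligned}
\xi_+\cdot Mv_+&=\nu V(J+O_*(\delta)),\\
\pm(\xi_+\times v_+)\cdot Mv_+&=\nu V^2\big((1+s^2)r^2+ss'r+\beta s-1+O_*(\delta)\big).
\end{aligned}
\end{equation}
Differentiating $v_+\cdot e_2$ and $v_+\cdot e_1$ by \eqref{CC} and \eqref{frame}, we find
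\begin{equation}\label{Vr}
\frac{V'}V=r+O_*(\delta),\qquad r'+r^2=2-\frac{2sJ}{1+s^2}+O_*(\delta).
\end{equation}

{\bf Step 3: an invariant interval.} Set $\omega=sr+s'/2$ and $\beta_1=s'^2/4-\beta s=\g^2/4-10\beta$. By \eqref{Vr},
\begin{equation}\label{riccati}
s\omega'=2-\omega^2+\beta_1-\frac{2-2\beta s-2ss'r}{1+s^2}+O_*(\delta).
\end{equation}
We have $s\ge10$, $0<s'\le\g s$ and $|\beta_1|\le10\g^2$. If $1\le\omega\le2$, then $|r|\le1/4$, and the last three terms in \eqref{riccati} have total size at most $1/10$. So $\omega'>0$ when $\omega=1$, and $\omega'<0$ when $\omega=2$. We choose $\omega(0)=3/2$. Then $1\le\omega\le2$ and $V>0$ on the whole interval. In particular $0.9s\le J\le1.1s$, so $\xi_+\cdot Mv_+>0$. Moreover
\[
(\log(V\sqrt s))'=\frac\omega s+O_*(\delta)\ge\frac1{2s}.
\]
Thus $V\sqrt s$ increases. As $s\le12$ for $\tau\le1/\g$, it has gained a factor $e^{1/(24\g)}$ by that time.

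\vskip 0.1 true cm
{\bf Step 4: the new shear.} Let $t_+$ correspond to $\tau=4\g^{-5}$, and choose $V(0)$ so that $|v_+||\xi_+|=h_+$ at $t_+$. The time $T_+$ corresponds to some $\tau\le4\g^{-5}+1$, and $|v_+|$ changes by a factor at most $2$ on $[t_+,T_+]$. Since $|v_+|=V(1+O_*(\delta))$, (1) and (2) follow from Step 3.

By \eqref{couplings}, the new coefficient $B_{12}$ equals $\nu(J/\sqrt{1+s^2}+O_*(\delta))\ge\nu/2\ge\g_+$. The new ratio $|B_{32}|/B_{12}$ equals
\[
\frac{|\omega^2+r^2-1-\beta_1|}{J}+O_*(\delta)\le\frac4s\le\g^4=\g_+^2,
\]
because $s\ge4\g^{-4}$ at $t_+$. This proves (3). \hfill$\square$

\section{Construction of a localized wave}

Fix a smooth function $0\le\vartheta_0\le1$ which vanishes on $(-\infty,1/2]$ and equals $1$ on $[1,\infty)$.

\hd{Lemma 7.1.} {\it For each integer $n\ge5$ there is $L(n)$ with the following property. Let $L\ge L(n)$, let $K$ be large in terms of $n,L$ and $(C_m)$, and put $k=K^L$. Let $X$ be $(K,1)$-admissible with constants $(C_m)$ and $\|\cR(X)\|_3\le k^{-n-3}$. Let $0<t_0<T$, and let $(\xi,v)$ solve \eqref{CC} on $[t_0,T]$ with matrix $M(t,0)$, where
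\begin{equation}\label{hypv}
1\le|\xi|\le K,\quad0<|v|\le K,\quad|v(t')|\le K|v(t)|\ \ (t'\le t),\quad|v(t_0)|\le k^{-n-3}.
\end{equation}
Then there is $Y=Y^*+\bar Y\in\cH$ such that the following hold.

(1) $Y^*$ vanishes unless $t>t_0$ and $|y|\le1/K$. The function $\bar Y$ has localized data and $\|\bar Y\|_n\le k^{-1}$. Also $\|Y\|_m\le k^{m-1/2}$ for $m\le n$.

(2) $\|\cR(X+Y)\|_2\le k^{-n}$.

(3) Up to errors of size at most $K^{-1}$, the passage from $X$ to $X+Y$ leaves $\rho,\na\rho,u,\dive u$ unchanged, and adds to $F$, $M$, $H$ the terms
\begin{equation}\label{incr}
\phi(y)\Big(F\int_{t_0}^t\vartheta F^{-1}v\,dt'\Big)\otimes F^T\xi,\qquad\phi(y)\,\vartheta\,v\otimes\xi,\qquad-2\phi(y)\,\vartheta\,(\xi\cdot Mv)\frac{\xi\otimes\xi}{|\xi|^2}.
\end{equation}
In \eqref{incr}, $F$ and $M$ are evaluated at $y=0$, and $\vartheta=\vartheta_0(K(t-t_0))$. The function $\phi$ is supported in $\{|y|\le1/K\}$, and $-1/K\le\phi\le1=\phi(0)$.}

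\vskip 0.1 true cm
{\bf Proof.} The letter $d$ denotes exponents which depend only on $n$ and on the number of derivatives taken. They do not depend on $L$ or $(C_m)$. The vector $\xi_0=F(t,0)^T\xi(t)$ is constant, and we extend $\xi$ by $\xi(t,y)=F^{-T}\xi_0$.

\vskip 0.1 true cm
{\bf Step 1: the transport equation.} Let $\pi_0$ be the orthogonal projection onto the plane $\xi_0^\perp$. The kernel of $\pi_0F^T$ is spanned by $\xi$. Let $G$ be the restriction of $\pi_0F^TF$ to that plane. For $z$ with values in $\xi_0^\perp$,
\begin{equation}\label{transport}
\pi_0F^T(\p_t^2+H)(Fz)=G\,(\p_t-\cA)z_t,\qquad\cA=-2G^{-1}\pi_0F^TF_t .
\end{equation}
We claim that the propagator $\Psi$ of $\p_t-\cA$ satisfies
\begin{equation}\label{prop}
|\Psi(t,t';y)|\ls K^d\,\frac{|v(t)|}{|v(t')|}\qquad(t_0\le t'\le t\le T,\ |y|\le\ell=K^{-d_0}),
\end{equation}
if the absolute constant $d_0$ is large.

Let first $y=0$. Then $Z_1=F^{-1}v$ is a solution. Write any other solution as $Z_2=\alpha Z_1+\beta Z_1^\perp/|Z_1|^2$, where $\beta=\det(Z_1,Z_2)$. Since $\tr\cA=-\p_t\log\det G$, the product $\beta\det G$ is constant. The equation gives $|\alpha_t|\ls|\cA||\beta||Z_1|^{-2}$. By the third condition in \eqref{hypv}, $|\alpha|+|\beta||Z_1|^{-2}\ls K^d|Z_2(t')|/|Z_1(t')|$ on $[t',T]$. This proves \eqref{prop} at $y=0$. As $|\cA(t,y)-\cA(t,0)|\ls K^d|y|$, Duhamel's formula and Gronwall's inequality extend it to $|y|\le\ell$, with the same exponent.

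Let $Z(t,y)=\Psi(t,t_0;y)Z_1(t_0)$. Differentiating its equation gives $|\p^\alpha Z|\ls K^d|v(t)|$ for $|y|\le\ell$, with exponents independent of $d_0$. Put $z=\int_{t_0}^t\vartheta Z\,dt'$.

\vskip 0.1 true cm
{\bf Step 2: the profile equations.} We look for $Y(t,y)=\eta(t,y,k\xi_0\cdot y)$, where $\eta(t,y,\theta)$ is $2\pi$-periodic in $\theta$. On such functions $\na$ acts as $\mathcal D=\na+k\xi\p_\theta$. The new deformation is $(I+\mathcal D\eta)F$, and the new density is $\tilde\rho=\rho/\det(I+\mathcal D\eta)$. For any scalar profile $q$, the identities $X_{tt}=\cR-\na p$ and $\na^2p=H+\na\cR$ give
\begin{equation}\label{resid}
(I+\mathcal D\eta)^T\big(\cR(X+Y)-\cR(X)\big)=(\na\cR)\eta+E_1+\mathcal D\big(p(\tilde\rho)-p(\rho)-\eta\cdot\na p-q\big),
\end{equation}
where $E_1=\eta_{tt}+H\eta+\mathcal Dq+(\mathcal D\eta)^T\eta_{tt}$. Let $\Gamma(s)=\rho/p^{-1}(p(\rho)+s)=1-c^{-2}s+O(s^2)$ and
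\[
E_2=\det(I+\mathcal D\eta)-\Gamma(q+\eta\cdot\na p).
\]
The last bracket in \eqref{resid} equals $p(\rho/(\Gamma+E_2))-p(\rho/\Gamma)$. So it suffices to make $E_1$ and $E_2$ small.

Insert $\eta=\sum_{j\ge1}k^{-j}\eta_j$ and $q=\sum_{j\ge2}k^{-j}q_j$. Since
\[
\det(I+\mathcal D\eta)=\det(I+\na\eta)+k\,\xi\cdot\adj(I+\na\eta)\,\p_\theta\eta,
\]
the only condition of order zero is $\xi\cdot\p_\theta\eta_1=0$. With $q_1=0$, the conditions of order $k^{-j}$ are
\begin{align}
&(\p_t^2+H)\eta_j+\na q_j+\xi\Big(\p_\theta q_{j+1}+\sum_{i+l=j+1}\p_\theta\eta_i\cdot\p_t^2\eta_l\Big)+\sum_{i+l=j}(\na\eta_i)^T\p_t^2\eta_l=0,\label{P1}\\
&\xi\cdot\p_\theta\eta_{j+1}+\dive_\rho\eta_j+c^{-2}q_j+\sum_{i+l=j+1}\xi\cdot\big((\dive\eta_i)I-\na\eta_i\big)\p_\theta\eta_l+\mathcal P_j=0.\label{P2}
\end{align}
Here $\mathcal P_1=0$, and $\mathcal P_j$ is a polynomial without constant term in $\eta_i,\na\eta_i,\p_\theta\eta_i,q_i$ with $i<j$. Its coefficients do not depend on $\theta$, and they and their derivatives are $O(K^d)$.

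\vskip 0.1 true cm
{\bf Step 3: solving the profile equations.} Write $g=\bar g+g^*$, where $\bar g$ is the mean in $\theta$. Let $\cM$ be the class of functions of $(t,y)$ with $\|g\|_m\ls K^d$ for each $m$. Let $\cO$ be the class of smooth profiles of mean zero, supported in $\{t>t_0,\ |y|\le\ell\}$, which together with all their derivatives are $O(K^d|v(t)|)$. The class $\cM+\cO$ is stable under products, derivatives and multiplication by the coefficients above. By \eqref{inverse}, $\cS$ preserves $\cM$. By \eqref{prop} and \eqref{hypv}, the solution of $G(\p_t-\cA)z_t=g\in\cO$ with zero data at $t_0$ lies in $\cO$.

Choose a periodic function $f$ of mean zero with $f'(0)=1$, $-1/K\le f'\le1$ and $|f^{(m)}|\ls K^m$. For instance, take $f'=(\chi_0(K\theta)-m_0)/(1-m_0)$ on $[-\pi,\pi]$, where $m_0$ is the mean of $\chi_0(K\theta)$. Set
\[
\eta_1=\chi_0(y/\ell)f(\theta)Fz\in\cO .
\]
Then $\xi\cdot\eta_1=0$. For $j=1$ the means of \eqref{P1} and \eqref{P2} vanish, because $f$ and $ff'$ have mean zero. By \eqref{transport}, $(\p_t^2+H)\eta_1$ is parallel to $\xi$ except for the term
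\[
E_0=\chi_0(y/\ell)f(\theta)\vartheta'FZ .
\]
We leave $E_0$ in the residual. On the support of $\vartheta'$ we have $|v|\le2|v(t_0)|$, so $E_0$ and its derivatives are $O(K^dk^{-n-3})$. Integrating \eqref{P1} and \eqref{P2} in $\theta$ now determines $q_2^*$ and $\xi\cdot\eta_2^*$ in $\cO$.

Let $j\ge2$. Suppose that $\eta_i,q_i$ for $i<j$, and also $q_j^*$ and $\xi\cdot\eta_j^*$, are known. We proceed in three stages.

(a) Write $\eta_j^*=Fz_j+(\xi\cdot\eta_j^*)\xi/|\xi|^2$ with $z_j\perp\xi_0$. Apply $\pi_0F^T$ to the oscillating part of \eqref{P1}. This removes the multiple of $\xi$, and leaves an equation $G(\p_t-\cA)\p_tz_j=g$ with a known $g\in\cO$. We solve it with zero data.

(b) A $\theta$-derivative has mean zero. So the means of the sums over $i+l=j+1$ involve only oscillating parts, which are now known. The means of \eqref{P1} and \eqref{P2} therefore read
\[
(\p_t^2+H)\bar\eta_j+\na\bar q_j=f_j,\qquad\dive_\rho\bar\eta_j+c^{-2}\bar q_j=g_j,
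\]
with known $f_j,g_j\in\cM$. We take $\bar\eta_j=\cS(f_j-\na(c^2g_j))$ and $\bar q_j=c^2(g_j-\dive_\rho\bar\eta_j)$.

(c) What remains of \eqref{P1} is a multiple of $\xi$ with mean zero, and what remains of \eqref{P2} has mean zero. Integration in $\theta$ determines $q_{j+1}^*$ and $\xi\cdot\eta_{j+1}^*$ in $\cO$.

We stop after $j=n+3$. Of the next order we keep only $q_{n+4}^*$ and the part of $\eta^*_{n+4}$ along $\xi$. Let $Y^*$ and $\bar Y$ come from the oscillating part and the mean of $\eta$.

\vskip 0.1 true cm
{\bf Step 4: the estimates.} Since $\bar\eta_1=0$, we have $\|\bar Y\|_n\ls K^dk^{-2}$ and $\|Y\|_m\ls K^dk^{m-1}$. Also $\det(I+\mathcal D\eta)=1+O(K^d/k)$, so $(I+\mathcal D\eta)^{-1}$ and its derivatives in $(t,y,\theta)$ are $O(K^d)$. The profiles $E_1,E_2$ and their derivatives are $O(K^dk^{-n-4})$ in $L^2_yL^\infty_\theta$. Hence \eqref{resid} gives $\|\cR(X+Y)\|_2\ls K^dk^{-n-1}$. If $L(n)$ is large compared with the finitely many exponents $d$ that occur, (1) and (2) follow.

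Let $\phi(y)=\chi_0(y/\ell)f'(k\xi_0\cdot y)$. Time derivatives do not act on the phase. So $X_t$, $X_{tt}$ and $\rho$ change by $O(K^d/k)$, and then so does $\na p=\cR-X_{tt}$. The new deformation is $F(I+\phi\,z\otimes\xi_0)+O(K^d/k)$, and this formula may be differentiated twice in $t$. Put $w=Fz_t=\vartheta FZ$. Since $z\cdot\xi_0=0$ and $\xi_t=-M^T\xi$, the new matrices $M$ and $H$ are, up to $O(K^d/k)$,
\[
M+\phi\,w\otimes\xi\qquad\text{and}\qquad H-\phi\,(w_t+Mw)\otimes\xi .
\]
The first increment has trace zero. Evaluating $F,z,w,\xi,M$ at $y=0$ in the three increments costs $O(K^d\ell)$, with $d$ independent of $d_0$. We fix $d_0$ so that this is $O(K^{-2})$. At $y=0$ we have $w=\vartheta v$ and $|\vartheta'v|\ls Kk^{-n-3}$. So \eqref{CC} gives \eqref{incr}. \hfill$\square$

\section{Proof of Theorem 1.1}

We need a smoothing which preserves the support of the data. Let $\chi_1=\chi_0(y/(2\ve))$, and for $K\ge K_0$ set
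\[
\tilde S_KZ=S_KZ-(1-\chi_1)\big(S_KZ|_{t=0}+t\,(\p_tS_KZ)|_{t=0}\big).
\]
At $t=0$ this function and its time derivative vanish for $|y|\ge\ve$. If $Z$ has localized data, Lemma 2.5 gives, for $m<n$,
\begin{equation}\label{smooth}
\|\tilde S_KZ\|_m\le c_m^1K^{m+1}\|Z\|_0,\qquad\|\tilde S_KZ-Z\|_m\ls\ve^{-m}K^{m+1-n}\|Z\|_n,
\end{equation}
with fixed constants $c_m^1$. Put $c_m=\max(c_m^0,2c_m^1)$.

We call $(X,K,\lambda,h,\g,t_0)$ a {\it state of order $N$} if $t_0\ge T_0/2$, $T=t_0+h^{-1/3}\le T_0$, and the following hold on $[0,T]$.

(i) $X$ is $(K,\lambda)$-admissible with constants $(c_m)$, and $|F|+|M|+|H|\le h^2$. At $t=0$, $X-y$ and $X_t$ vanish for $|y|\ge\ve$.

(ii) $\|\cR(X)\|_0\le K^{-100N}$.

(iii) $M(\cdot,0)$ is an $(h,\g)$-shear at $t_0$, with $|E|\le1/h$.

(iv) $(\log K)^2\le\g^{-1}\le h^{1/D}$ and $\log h\le(\log K)^{1/3}$.

By (iv), any fixed power of $h$ is at most $e^{\sqrt{\log K}}$ when $K$ is large.

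\hd{Lemma 8.1.} {\it For each $N\ge10$ there is $K(N)$, independent of $\ve$, with the following property. A state of order $N$ with $K\ge K(N)$ and $\lambda\le3/4$ has a successor of order $N+1$,
\[
(X_+,\ K_+,\ \lambda+K^{-1/2},\ h_+=h^{5D},\ \g_+=\g^2,\ t_+),
\]
with $K_+\ge K^2$ and $t_0<t_+<T_+\le T$. Moreover:

(1) $\|X_+-X-Y^*\|_N\le K^{-N}$, where $Y^*$ vanishes unless $t>t_0$ and $|y|\le1/K$.

(2) The quantities $\rho,\na\rho,u,\dive u$ change by at most $3/K$. So does $M$ outside $\{t>t_0,\ |y|\le1/K\}$.

(3) The new velocity satisfies $|\curl u|\ge h_+/3$ at $y=0$ for $t\in[t_+-h^{-2},t_+]$.}

\vskip 0.1 true cm
{\bf Proof.} Set
\[
n=1000N,\quad L=\max\{L(n),\,n,\,(5D)^3\},\quad k=\ka^L,\quad K_+=k^2 .
\]
Apply Lemma 5.2 with $N'=(n+3)L$, and put $X'=X+\eta$. By Lemma 2.3 (3), $X'$ is $(\ka,1)$-admissible with constants depending only on $N$. Its matrix $M'(\cdot,0)$ is still an $(h,\g)$-shear at $t_0$. Lemma 6.2 provides $t_+,T_+$ and $(\xi_+,v_+)$, and we restrict all functions to $[0,T_+]$. By (iv),
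\[
|v_+(t_0)|\le hh_+e^{-(\log K)^2/24}\le k^{-n-3}
\]
for large $K$. So Lemma 7.1 applies to $X'$ and $(\xi_+,v_+)$, with $\ka$ in place of $K$. These choices are not circular, because $L(n)$ does not depend on the constants of $X'$. With the resulting $Y$, define
\[
Z=\eta+Y,\qquad X_+=X+\tilde S_{K_+}Z .
\]

The function $Z$ has localized data, $\|Z\|_0\le1$ and $\|Z\|_n\le k^n$. By \eqref{smooth},
\[
\|X_+-y\|_m\le c_mK_+^{m+1}\quad(m\ge0),\qquad\|X_+-X'-Y\|_N\ls k^{2N+3-n}.
\]
This proves (1). We have $\|X'+Y-y\|_5\ls k^5$. As in Lemma 2.3 (3), the passage from $X'+Y$ to $X_+$ therefore changes the residual in $\|\cdot\|_0$, and $\rho,\na\rho,u,\dive u,F,M,H$ pointwise, by at most $k^{100}k^{2N+3-n}\le k^{-n/2}$. Hence
\[
\|\cR(X_+)\|_0\le2k^{-n/2}\le K_+^{-100(N+1)},
\]
which is (ii). Apart from the terms \eqref{incr}, each of the listed quantities has changed by at most $3/K$ in total. This proves (2).

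By (i) and Lemma 6.2 (1), the terms \eqref{incr} are bounded by $h^{11}h_+$. So the new matrices satisfy $|F|+|M|+|H|\le h_+^2$. These terms vanish at $t=0$. They are supported in $\{|y|\le\ka^{-1}\}$, where
\[
h_+^2\le K^{-1}\Lambda^{-2}|y|^{-1/16}.
\]
Since $\phi\ge-1/\ka$ and $\xi_+\cdot M'v_+\ge0$, the third of them is at most $h_+^2/\ka\le1/K$ as a quadratic form. Thus \eqref{A2}--\eqref{A4} hold with $\lambda+K^{-1/2}$, and (i) follows.

On $[t_+-h^{-2},T_+]$ we have $\vartheta=1$, and therefore
\begin{equation}\label{newM}
M_+(t,0)=M'(t,0)+v_+\otimes\xi_++E_+,\qquad|E_+|\le2/\ka\le1/h_+ .
\end{equation}
The identity $M_t=-M^2-H$ gives $|M'|+|\p_tM'|\le h^5=h_+^{1/D}$. So (iii) follows from Lemma 6.2 (3). On $[t_+-h^{-2},t_+]$ we have $|M'(t,0)|\le3h$, whence $|\xi_+\times v_+|=|\xi_+||v_+|\ge h_+/2$. Then \eqref{newM} gives (3). Finally $\log K_+=40L\log K$ and $(5D)^3\le40L\le\log K$, so (iv) is preserved. \hfill$\square$

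\hd{Proof of Theorem 1.1.} We first check that $(X_0,K_0,\frac12,h_0,\g_0,T_0/2)$ is a state of every order when $\ve$ is small. Conditions (i) and (iv) follow from Section 2, and $\cR(X_0)=0$. By \eqref{steady2}, $M(t,0)=B+v\otimes\xi$, where
\[
B=\na U,\qquad\xi=\na\Pi,\qquad v=-\mu U
\]
are evaluated at $\Phi_t(0)$. Lemma 2.1 gives $\dot\xi=-B^T\xi$, $\xi\cdot v=0$ and $\dot v=Bv=\mu\xi$. So \eqref{CC} holds, $B_{12}=|\na\Pi|/|U|>0$ and $B_{32}=0$. This is (iii).

We may assume that $K(N)$ increases to infinity. Let $N_0$ be the largest $N$ with $K(N)\le K_0$. Then $N_0\to\infty$ as $\ve\to0$. We apply Lemma 8.1 repeatedly and obtain states $(X_j,K_j,\lambda_j,h_j,\g_j,t_j)$ of order $N_j$. Here $N_{j+1}=N_j+1$ if $K_{j+1}\ge K(N_j+1)$, and $N_{j+1}=N_j$ otherwise. The process never stops, since $\lambda_j\le\frac12+\sum_iK_i^{-1/2}\le\frac34$. Clearly $N_j\to\infty$. The nested intervals $[t_j,t_j+h_j^{-1/3}]$ shrink to a time $T_*\in[T_0/2,T_0]$.

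By Lemma 8.1 (1), $X_j-y$ converges in every norm $\|\cdot\|_m$ on $[0,T']$ for each $T'<T_*$. The limit $X$ satisfies $\cR(X)=0$. It defines a solution of \eqref{Euler} with $(\rho-1,u)\in C([0,T_*);H^m)$ for all $m$. By (i), its data are at rest for $|x|\ge\ve$. All the functions $Y^*$ vanish for $t\le T_0/2$, so $\|X-X_0\|_{N_0}\le2\ve^{2N_0}$ on that interval. Hence, for each fixed $m$, the data differ from $(\rho_s,u_s)$ by $O(\ve^m)$ in $C^m$ as $\ve\to0$.

Since $\sum_jK_j^{-1}\le2\ve^2$, Lemma 8.1 (2) and \eqref{steady} give
\begin{equation}\label{final}
|u|+|\na\rho|\ls\ve,\qquad|\rho-1|+|\dive u|\ls\ve^2\qquad\text{on }[0,T_*)\times\R^3 .
\end{equation}
For $t\le t_{j+1}$, the steps after the construction of $X_{j+1}$ change $M$ by $O(\ve^2)$ in total. By Lemma 8.1 (3), at the particle $y=0$,
\[
\int_0^{T_*}|\curl u|\,dt\ge\frac14h_{j+1}h_j^{-2}\longrightarrow\infty .
\]
By uniqueness of smooth solutions, $T_*$ is the lifespan.

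It remains to study the time $T_*$. By Lemma 8.1 (1), $X$ is smooth on $[0,T_*]\times\{y\ne0\}$, with Jacobian close to $1$. It is continuous on $[0,T_*]\times\R^3$ because $X_t$ is bounded. The map $X(T_*,\cdot)$ is onto, being a uniform limit of diffeomorphisms with bounded displacement. Suppose that $X(T_*,y_1)=X(T_*,y_2)$ with $y_1\ne0$ and $y_2\ne y_1$. Take a small ball around $y_1$ which excludes $y_2$. For $t$ close to $T_*$, its image under $X(t,\cdot)$ contains a fixed ball around $X(T_*,y_1)$, and hence contains $X(t,y_2)$. This contradicts the injectivity of $X(t,\cdot)$. So $X(T_*,\cdot)$ is bijective, and $(\rho,u)$ is smooth up to $T_*$ away from the point $X(T_*,0)$.

By Lemma 8.1 (2), the $j$-th step changes $M$ by at most $3/K_j$ for $|y|>1/K_j$, and by at most $e^{\sqrt{\log K_j}}$ elsewhere. Hence $\na u(t)$ is bounded in $L^\infty+L^r$ for every $r<\infty$. Morrey's inequality then bounds $u(t)$ in $C^\alpha$ for every $\alpha<1$.

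Finally we return to the original variables, replacing $(\rho,u)(t,x)$ by $(\rho,u)(\ve t,\ve x)$. The lifespan becomes $T_\ve=T_*/\ve$, the integral in \eqref{blowup} is unchanged, and each derivative gains a factor $\ve$. So (2) and (4) hold, and \eqref{final} together with the mass equation gives (3). The steady velocity becomes $\ve A(\Pi)U$. The steady flow differs from the rest state by $O(\ve\mu^m)=O(\ve|\log\ve|^{2Dm})$ in $H^m$, which gives (1). \hfill$\square$

\end{document}
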